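# Solitary waves on a falling viscous film: existence for the free boundary Navier–Stokes equations in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free boundary incompressible Navier–Stokes equations have solitary waves sustained by gravity alone. For every liquid with positive viscosity and surface tension, every sufficiently thin film on a vertical wall carries a fully localized three-dimensional solitary wave. The wave persists when the wall is slightly tilted. We also construct planar solitary waves near the onset of instability at every angle of inclination. The wall satisfies the no-slip condition, and no spectral hypothesis is assumed.

## 1. Introduction

### 1.1. The problem

A liquid with density $\varrho$, kinematic viscosity $\nu$ and surface tension $\sigma>0$ flows under gravity $g_0$ down a plane inclined at an angle $\theta\in(0,\pi/2]$ to the horizontal. Take the undisturbed thickness $h_0$ as the unit of length and $g_0h_0^2\sin\theta/\nu$ as the unit of velocity. Three parameters remain:
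$$
R=\frac{g_0h_0^3\sin\theta}{\nu^2},\qquad G=\cot\theta,\qquad S=\frac{\sigma}{\varrho g_0h_0^2\sin\theta}.
$$
Let $x\in\mathbb R^d$, $d\in\{1,2\}$, be the coordinate along the wall, $z$ the normal coordinate, and $e=e_1$ the downhill direction. A wave of speed $c$ occupies $\{0<z<1+\eta(x)\}$ in the moving frame. After removing the hydrostatic pressure, it satisfies
$$
\begin{aligned}
&R(u-ce)\cdot\nabla u-\Delta u+\nabla p=e,\quad \operatorname{div}u=0 &&\text{for }0<z<1+\eta,\\
&u=0&&\text{at }z=0,\\
&(pI-\mathbb Du)n=(G\eta-S\kappa(\eta))\,n&&\text{at }z=1+\eta,
\end{aligned}\tag{1.1}
$$
and the kinematic condition
$$
(u-ce)\cdot n=0\qquad\text{at }z=1+\eta.\tag{1.2}
$$
Here $\mathbb Du=\nabla u+\nabla u^{\mathsf T}$, $n=(-\nabla\eta,1)$, and $\kappa(\eta)=\operatorname{div}\big(\nabla\eta/\sqrt{1+|\nabla\eta|^2}\big)$.

The flat Nusselt flow is
$$\eta=0,\qquad p=0,\qquad u=U(z)e,\qquad U(z)=z-z^2/2.$$
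It is unstable to long waves when $R>R_c:=5G/2$ [4, 24]. A *solitary wave* is a classical solution of (1.1)–(1.2) with $\eta\not\equiv0$ for which $\eta$, $u-U(z)e$ and $p$ tend to zero as $|x|\to\infty$, uniformly in $z$. It is *planar* if $d=1$ and *fully localized* if $d=2$.

### 1.2. Previous results

Solitary waves on falling films were observed by Kapitza and Kapitza [10], and localized three-dimensional ones were measured in [2]. They have mostly been studied numerically or through long-wave models [5, 18, 23]. Localized "horseshoe" pulses were computed for models in [17, 22], and the Zakharov–Kuznetsov equation was derived formally for films in [14]. One-dimensional pulses of the KdV–Kuramoto–Sivashinsky model were constructed rigorously by Ogawa [16].

The rigorous theory of traveling waves for the Navier–Stokes problem has two parts.

* **Forced waves.** Leoni and Tice [13] constructed solitary waves generated by a small moving force or stress. Inclined layers were treated in [11], and large forced periodic waves in [25]. Stevenson and Tice [20] developed the forced theory for the shallow water equations. Their dissipation identity shows that forcing is necessary over a horizontal bed.
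* **Waves driven by gravity alone.** Stevenson and Tice [21] constructed planar bores, which connect different heights, in a shallow regime with Navier slip. Abraham and Wheeler [1] constructed global branches of planar periodic waves; see also the Hopf bifurcation analysis in [15]. Stevenson [19] found periodic roll waves of the two-dimensional shallow water model.

To my knowledge, no unforced solitary wave of (1.1)–(1.2) has been constructed in any dimension. For inviscid fluids, planar solitary waves go back to Lavrentiev and to Friedrichs and Hyers [7], and fully localized ones to Groves and Sun [9]. We prove the viscous counterparts of both results.

### 1.3. Results

Let $Q$ be the positive radial decaying solution of
$$-\Delta Q+Q=Q^2\quad\text{in }\mathbb R^d,$$
and put $C_d=\|\Delta Q\|_{L^2}^2/\|\partial_1Q\|_{L^2}^2$. For $d=1$ we have $Q=\frac32\operatorname{sech}^2(x/2)$ and $C_1=5/7$. All our waves have the form
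$$
c=1+\varepsilon^2,\qquad \eta(x)=\varepsilon^2f(\varepsilon x),\qquad \|f-Q\|_{C_b^3}+\|\nabla(f-Q)\|_{H^2}=o(1).\tag{1.3}
$$

**Theorem 1 (fully localized waves).** *Let $d=2$ and $\tau\in(0,1)$. There is $\delta_*>0$ such that, whenever*
$$R>0,\qquad 0\le 5G\le\tau R,\qquad RS+S^{-1}\le\delta_*,$$
*the system (1.1)–(1.2) has a solitary wave that is even in $x_2$. It satisfies (1.3) with*
$$\varepsilon^2=\frac{2(R-5G)}{5C_2S}\,(1+o(1)).$$
*The $o(1)$ terms tend to zero uniformly as $RS+S^{-1}\to0$.*

On a vertical wall, $G=0$, $RS=\sigma h_0/(\varrho\nu^2)$ and $S^{-1}=\varrho g_0h_0^2/\sigma$. This gives the following statement.

**Corollary.** *For all $\varrho,\nu,\sigma,g_0>0$, every sufficiently thin film on a vertical wall carries a fully localized three-dimensional solitary wave.*

**Theorem 2 (planar waves at every inclination).** *Let $d=1$.*

*(a) For each $G_1\ge0$ there is $\delta_*>0$ such that a solitary wave exists whenever $0\le G\le G_1$, $R>R_c$ and $(R-R_c)S+S^{-1}\le\delta_*$. As $(R-R_c)S+S^{-1}\to0$, it satisfies (1.3) with*
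$$\varepsilon^2=\frac{14(R-R_c)}{25S}(1+o(1)).$$

*(b) For each $G>0$ there is a finite set $\mathcal E(G)\subset(0,\infty)$ with the following property. If $S\in(0,\infty)\setminus\mathcal E(G)$, then for every small $\varepsilon>0$ there is $R=R_c+O(\varepsilon^2)$ for which a solitary wave exists. It satisfies (1.3) as $\varepsilon\to0$.*

Section 7 shows that the localized wave drags a long trough behind it, and computes the limiting shape of that trough. Our waves have small amplitude and our thresholds are not explicit. We do not address stability, or the regime of large $RS$ typical of experiments with water.

### 1.4. Method

We first solve (1.1) for a prescribed $\eta$. Condition (1.2) then becomes an exact scalar equation for $f$. With $\delta=S\varepsilon$, its leading terms are
$$
\partial_1(f-\Delta f-f^2)=\tfrac{\delta}{3}\big(\Delta^2f+\text{second order terms}\big).
$$
We solve it up to one Lagrange multiplier by a long-wave fixed point argument in the spirit of [8]. The multiplier is removed by balancing energy input against dissipation, as is familiar from the model equations [16].

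For $d=2$ the perturbation is singular, because its transverse part is not an $x_1$-derivative. On a vertical wall there is not even second order transverse diffusion, which is what the anisotropic Sobolev spaces of [13, 20] rely on. We replace those spaces by a Fourier algebra with a singular anisotropic weight, together with an ideal of functions with bounded Fourier transform. The surface and the downhill velocity lie in the algebra. The key observation is that the transverse velocity lies in the ideal.

We use two standard results.

* **Korn's inequality** [3]. If $v\in H^1(\mathbb R^d\times(0,1);\mathbb R^{d+1})$ vanishes at $z=0$, then $\|v\|_{H^1}\lesssim\|\mathbb Dv\|_{L^2}$.
* **Nondegeneracy** [6, 12]. The function $Q$ is Schwartz, and the self-adjoint Fredholm operator $1-\Delta-2Q:H^2\to L^2$ has kernel $\operatorname{span}\{\partial_jQ\}$.

## 2. Parameters and function spaces

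Throughout,
$$
c=1+\varepsilon^2,\qquad\delta=S\varepsilon,\qquad\rho=\frac{2R/5-dG}{S\varepsilon^2},\qquad\beta=\frac{G}{S\varepsilon^2}.
$$
Fix $\rho_1>0$. We treat three regimes together.

* **(A)** $d=2$, $0\le\rho,\beta\le\rho_1$, and $\delta+S^{-1}$ is small. Then $R+G\lesssim\delta\varepsilon$.
* **(B)** $d=1$, $0\le G\le G_1$, $0\le\rho\le\rho_1$, and $\delta+S^{-1}$ is small.
* **(C)** $d=1$, $G>0$ and $S\notin\mathcal E(G)$ are fixed, $|\rho|\le\rho_1$, and $\varepsilon$ is small. The set $\mathcal E(G)$ is defined in Section 3.3.

The notation $o(1)$ refers to the small quantity of the regime. In (A) and (B), implicit constants depend only on $\rho_1$ and $G_1$. In (C) they depend on $G$ and $S$ but not on $\rho_1$, although the threshold for $\varepsilon$ and the $o(1)$ terms may depend on $\rho_1$. In every case $R\ge0$ and $G$ are bounded, and $\varepsilon,\delta\le1$.

We write $\hat f(k)=\int fe^{-ik\cdot x}dx$ and identify Fourier multipliers with their symbols. Set
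$$\xi=k_1,\qquad r=|k|,\qquad\mu=\min(1,r),\qquad K=k/\varepsilon.$$
For $d=1$ let $\omega\equiv1$. For $d=2$ let
$$
\omega(K)=\min\Big\{1,\ \delta^{-1/2}|K_1|^{3/4}+\delta\big(\beta|K|+|K|^3\big)\Big\}.
$$
Define the weights $\Psi(K)=\langle K\rangle^{-10}$ and $\Phi=\Psi/\omega$.

**Lemma 2.1.**

1. *We have $|K_1|\le\langle K\rangle\omega$ and $\Psi\le\Phi\le(1+\delta^{1/2}|K_1|^{-3/4})\Psi$. Also $\Phi=\Psi$ when $r\ge1$.*
2. *$\Phi*\Psi\lesssim\Psi$ and $\Phi*\Phi\lesssim\Phi$.*
3. *$\int\langle K\rangle^7\Phi\,dK+\int|K|^2\langle K\rangle^4\Phi^2\,dK\lesssim1$.*

*Proof.* If $\omega<1$, then $|K_1|<1$, so $|K_1|\le|K_1|^{3/4}\le\omega$. If $d=2$ and $r\ge1$, then $\delta|K|^3\ge S\varepsilon^{-2}\ge1$. Part 1 follows.

The function $\omega^{-1}\le1+|K_1|^{-3/4}$ is uniformly locally integrable. This gives the first bound in part 3. Together with $\langle K\rangle^{10}\lesssim\langle K'\rangle^{10}+\langle K-K'\rangle^{10}$, it also gives $\Phi*\Psi\lesssim\Psi$. Since $\omega(K)\lesssim\omega(K')+\omega(K-K')$, we get $\omega\,(\Phi*\Phi)\lesssim\Phi*\Psi\lesssim\Psi$.

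For the last integral, part 1 leaves only the term $K_2^2$ on the set $\{\omega<1\}$. The substitution $K_1=\delta^2K_2^4s$ gives
$$\int_{\mathbb R}\big(\delta^{-1/2}|K_1|^{3/4}+\delta|K_2|^3\big)^{-2}dK_1=CK_2^{-2},$$
which suffices. ∎

### Spaces for the flow

For a function of $\zeta\in(0,1)$, put
$$\|v\|_{j,k}=\sum_{i\le j}\langle k\rangle^{j-i}\|\partial_\zeta^iv\|_{L^2(0,1)}.$$
Then $\|v\|_{L^\infty}\lesssim\langle k\rangle^{-1/2}\|v\|_{1,k}$. For $W\in\{\Phi,\Psi\}$, define Banach spaces of functions of $x$ and of $(x,\zeta)$ by
$$
\|g\|_{B^s_W}=\operatorname*{ess\,sup}_k\frac{\varepsilon^d\langle k\rangle^s|\hat g(k)|}{W(k/\varepsilon)},\qquad
\|v\|_{Z^j_W}=\operatorname*{ess\,sup}_k\frac{\varepsilon^d\|\hat v(k,\cdot)\|_{j,k}}{W(k/\varepsilon)}.
$$
By Lemma 2.1 and $\langle k\rangle\lesssim\langle k'\rangle\langle k-k'\rangle$, the following hold with uniform constants.

* **(P1)** Multiplication is bounded $B^s\times B^s\to B^s$ for $s\ge0$, $B^j\times Z^j\to Z^j$, and $Z^1\times Z^0\to Z^0$, with weight $\Phi$ throughout. If either factor has weight $\Psi$, so does the product.
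* **(P2)** For $j\ge1$, first derivatives map $Z^j_W\to Z^{j-1}_W$, and the trace at $\zeta=1$ maps $Z^j_W\to B_W^{j-1/2}$.
* **(P3)** For $j\ge1$, $\partial_1$ maps $Z^j_\Phi\to Z^{j-1}_\Psi$, because $|\xi|\Phi\le(\varepsilon+r)\Psi$.

### Spaces for the rescaled surface

Put
$$\Lambda=1+(\mu/\varepsilon)^2+\delta(\mu/\varepsilon)^3,\qquad\Theta=\Lambda\,\langle\varepsilon K\rangle^{5/2},$$
regarded as functions of $K$. They satisfy $1\le\Theta\lesssim\langle K\rangle^6$ and $\Theta(K+K')\lesssim\Theta(K)\Theta(K')$.

Let $\mathcal X$ and $\mathcal Y$ consist of real functions, even in $x_2$ if $d=2$, with finite norms
$$
\|f\|_{\mathcal X}=\operatorname*{ess\,sup}_K\frac{\Theta|\hat f(K)|}{\Phi},\qquad
\|F\|_{\mathcal Y}=\operatorname*{ess\,sup}_K\frac{\langle\varepsilon K\rangle^{5/2}|\hat F(K)|}{|K_1|\Phi+|K|\Psi}.
$$
Since $Q$ is Schwartz, $|\hat Q|+|\widehat{\partial_1Q}|\lesssim\Psi/\Theta$. Lemma 2.1 gives
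$$
\|fg\|_{\mathcal X}\lesssim\|f\|_{\mathcal X}\|g\|_{\mathcal X},\qquad
|\widehat{Qf}|\lesssim\|f\|_{\mathcal X}\frac{\Psi}{\Theta},\qquad
\|f\|_{C^7_b}+\|\nabla f\|_{H^2}\lesssim\|f\|_{\mathcal X}.\tag{2.1}
$$

## 3. The linearized flow

### 3.1. Solvability under a prescribed surface

Let $V=\{\varphi\in H^2(0,1):\varphi(0)=\varphi'(0)=0\}$ and $t=iR\xi$. The Orr–Sommerfeld form on $V$ is
$$
\mathcal B(\varphi,\chi)=\mathcal B_0(\varphi,\chi)+t\int_0^1\big[(U-c)(\varphi'\bar\chi'+r^2\varphi\bar\chi)-U'\varphi\bar\chi'\big],
$$
where
$$\mathcal B_0(\varphi,\chi)=\int_0^1\big[(\varphi''+r^2\varphi)(\bar\chi''+r^2\bar\chi)+4r^2\varphi'\bar\chi'\big].$$

Apply Korn's inequality to $e^{ik\cdot x}v(\zeta)$ times a slowly varying cutoff. This gives $\|v\|_{1,k}\lesssim\|\mathbb Dv\|_{L^2(0,1)}$ whenever $v(0)=0$, with $\nabla_x$ replaced by $ik$. Taking $v=(\varphi',-ir\varphi)$ at wavenumber $r$, we obtain $\mathcal B_0(\varphi,\varphi)\gtrsim\|\varphi\|_{2,k}^2$.

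The next lemma is a form of the classical argument bounding Orr–Sommerfeld wave speeds. It uses that the wave is faster than the fluid, and it needs no smallness of $R$.

**Lemma 3.1.** *For $c\ge1$ and $\varphi\in V$, we have $|\mathcal B(\varphi,\varphi)|\gtrsim\|\varphi\|_{2,k}^2$.*

*Proof.* Since $U'(1)=0$ and $U''=-1$, we have $\operatorname{Re}\int U'\varphi\bar\varphi'=\frac12\|\varphi\|_{L^2}^2$. Also $c-U\ge\frac12$. Hence
$$|\operatorname{Im}\mathcal B(\varphi,\varphi)|\ge\tfrac12|t|\big(\|\varphi'\|_{L^2}^2+\|\varphi\|_{L^2}^2\big)\ge|t|\,\|\varphi\|_{L^2}\|\varphi'\|_{L^2}.$$
On the other hand, $\operatorname{Re}\mathcal B(\varphi,\varphi)\ge\mathcal B_0(\varphi,\varphi)-|t|\,\|\varphi\|_{L^2}\|\varphi'\|_{L^2}$. Add the two inequalities. ∎

Write $v=(v_\parallel,w)$ with $v_\parallel\in\mathbb R^d$. Let $v_\perp$ denote all components of $v$ other than $v_1$. On the slab $\mathbb R^d\times(0,1)$ define
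$$
\mathcal L(v,\pi)=\Big(-\Delta v+\nabla\pi+R(U-c)\partial_1v+RU'we,\ \ \operatorname{div}v,\ \ (\pi I-\mathbb Dv)e_{d+1}\big|_{\zeta=1}\Big).
$$
By (P2) and (P3), $\mathcal L$ is bounded from $\mathcal U$ to $\mathcal F$, where
$$
\begin{aligned}
\mathcal U&=\{(v,\pi):\ v_1\in Z^2_\Phi,\ v_\perp\in Z^2_\Psi,\ \pi\in Z^1_\Psi,\ v|_{\zeta=0}=0\},\\
\mathcal F&=\{(F,E,T):\ F_1\in Z^0_\Phi,\ T_1\in B^{1/2}_\Phi,\ F_\perp\in Z^0_\Psi,\ E\in Z^1_\Psi,\ T_\perp\in B^{1/2}_\Psi\}.
\end{aligned}
$$

**Lemma 3.2.** *The map $\mathcal L:\mathcal U\to\mathcal F$ is invertible, with uniformly bounded inverse.*

*Proof.* Fix $k$ and consider the Fourier transformed problem $\mathcal L(k)(v,\pi)=(F,E,T)$. Its weak form is $\operatorname{div}v=E$ together with
$$
\int_0^1\Big[\tfrac12\mathbb Dv:\overline{\mathbb D\chi}+R\big(i\xi(U-c)v+U'we\big)\cdot\bar\chi-\pi\,\overline{\operatorname{div}\chi}\Big]=\int_0^1(F-\nabla E)\cdot\bar\chi-T\cdot\bar\chi(1)
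$$
for all vector fields $\chi\in H^1$ with $\chi(0)=0$.

The form in $(v,\chi)$ is bounded for $\|\cdot\|_{1,k}$, and its modulus is coercive on divergence-free fields. For $d=2$ this follows from Korn's inequality, because $R$ is small. For $d=1$ such fields are $(\varphi',-i\xi\varphi)$ with $\varphi\in V$, the form equals $\mathcal B$, and Lemma 3.1 applies.

The divergence has a right inverse that is uniformly bounded from $L^2$ to $\|\cdot\|_{1,k}$:
$$w(\zeta)=\int_0^\zeta e^{-r(\zeta-s)}E(s)\,ds,\qquad v_\parallel=-ikw/r,$$
with $v_\parallel=0$ if $k=0$. The Lax–Milgram theorem and the usual recovery of the pressure now give a unique weak solution. They bound $\langle k\rangle(\|v\|_{1,k}+\|\pi\|_{0,k})$ by the right side of (3.1) below.

Next, read off $\partial_\zeta^2w$ from the divergence equation, $\partial_\zeta\pi$ from the normal momentum equation, and $\partial_\zeta^2v_\parallel$ from the tangential ones. This gives
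$$
\|v\|_{2,k}+\|\pi\|_{1,k}\lesssim\|F\|_{0,k}+\|E\|_{1,k}+\langle k\rangle^{1/2}|T|.\tag{3.1}
$$

It remains to show that the contribution of $(F_1,T_1)$ to $(v_\perp,\pi)$ has weight $\Psi$. Only $d=2$ and $r\le1$ matter. When $\xi=0$ and the only nonzero data are $F_1$ and $T_1$, the solution is $v_\perp=0$, $\pi=0$, with
$$-v_1''+k_2^2v_1=F_1,\qquad v_1(0)=0,\qquad -v_1'(1)=T_1.$$
For $r\le1$, $\mathcal L(k)$ is polynomial in $k$ and has bounded inverse, so $\mathcal L(k)^{-1}$ is Lipschitz in $k$. The block in question is therefore $O(|\xi|)$. Since $|\xi|\Phi\le2\Psi$ there, the proof is complete. ∎

### 3.2. Two response functions

Define $\varphi_a,\varphi_b\in V$ by
$$\mathcal B(\varphi_a,\chi)=\bar\chi'(1),\qquad\mathcal B(\varphi_b,\chi)=\bar\chi(1)\qquad(\chi\in V),$$
and put $a=\varphi_a(1)$, $b=\varphi_b(1)$. Integration by parts shows that both functions solve
$$
(\partial_\zeta^2-r^2)^2\varphi=t\big[(U-c)(\partial_\zeta^2-r^2)\varphi+\varphi\big].\tag{3.2}
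$$
It also shows that the pair
$$
\big(\varphi''+r^2\varphi,\ \ \varphi'''-3r^2\varphi'-t(U-c)\varphi'\big)\big|_{\zeta=1}\tag{3.3}
$$
equals $(1,0)$ for $\varphi_a$ and $(0,-1)$ for $\varphi_b$.

At $R=0$ the solutions are combinations of $\sinh r\zeta-r\zeta\cosh r\zeta$ and $\zeta\sinh r\zeta$. Solving for the two coefficients gives
$$
a_0=\frac1{2(\cosh^2r+r^2)},\qquad b_0=\frac{\sinh r\cosh r-r}{2r^3(\cosh^2r+r^2)}.
$$
In particular, $\frac12-a_0\asymp\mu^2$, $a_0=\frac12-r^2+O(r^4)$, $b_0(0)=\frac13$, and $r^3b_0\to\frac12$ as $r\to\infty$.

**Lemma 3.3.** *For bounded $R\ge0$ and $c=1+\varepsilon^2\in[1,2]$, the following hold.*

1. *$|a|\lesssim\langle r\rangle^{-2}$ and $|b|\asymp\langle r\rangle^{-3}$.*
2. *As functions of $(R,c)$, $a$ and $b$ have Lipschitz constants $O(|\xi|\langle r\rangle^{-4})$ and $O(|\xi|\langle r\rangle^{-5})$ respectively.*
3. *$\operatorname{Im}a=R\xi\big(\frac2{15}+O(\varepsilon^2+r^2)\big)$ and $\operatorname{Re}b=\frac13+O(r^2)$.*
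4. *If $d=1$, then $a$ and $b$ are real analytic in $\xi\in\mathbb R$, and for $|\xi|\le1$,*
$$a=\tfrac12-\xi^2+\tfrac2{15}t+\tfrac1{28}t^2+O(\varepsilon^2|\xi|+|\xi|^3),\qquad b=\tfrac13+\tfrac5{56}t+O(\varepsilon^2|\xi|+\xi^2).$$

*Proof.* On $(V,\|\cdot\|_{2,k})$, the functionals $\chi\mapsto\chi(1)$ and $\chi\mapsto\chi'(1)$ have norms comparable to $\langle r\rangle^{-3/2}$ and $\langle r\rangle^{-1/2}$. Part 1 follows from Lemma 3.1 and $\bar b=\mathcal B(\varphi_b,\varphi_b)$. The form $\mathcal B$ is Lipschitz in $(R,c)$ with constant $O(|\xi|\langle r\rangle^{-2})$, so the resolvent identity gives part 2.

The form is a polynomial in $(r^2,t,c)$ with real coefficients. Thus $a$ and $b$ are analytic in these variables wherever the form is invertible, and their Taylor coefficients at $(0,0,c)$ are real.

At $r=0$ write $\varphi=\sum_jt^j\varphi_j$. The leading terms satisfy $\varphi_{a,0}'=\zeta$ and $\varphi_{b,0}'=U$. The later terms satisfy
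$$\varphi_{j+1}'''=(U-c)\varphi_j'-U'\varphi_j,\qquad\varphi_{j+1}''(1)=0.$$
Multiplying by $-U$ and integrating by parts gives
$$\varphi_{j+1}(1)=\int_0^1\big(\tfrac18+cU-\tfrac32U^2\big)\varphi_j'\,d\zeta.$$
At $c=1$ we have $\varphi_{a,1}'=\zeta/3-\zeta^3/6+\zeta^4/24$. Evaluating the integrals,
$$\varphi_{a,1}(1)=\tfrac2{15},\qquad\varphi_{a,2}(1)=\tfrac1{28},\qquad\varphi_{b,1}(1)=\tfrac5{56}.$$
Together with the expansion of $a_0$, this proves parts 3 and 4 for small $r$. For $r$ bounded away from zero, the estimates follow from parts 1 and 2. ∎

### 3.3. The symbol of the surface equation

Define
$$
L(k)=i\xi\big(c-\tfrac12-a\big)-r^2(G+Sr^2)\,b,\tag{3.4}
$$
and
$$\ell(K)=\varepsilon^{-3}L(\varepsilon K),\qquad M=\frac{iK_1}{\ell},\qquad M_0=\frac1{1+|K|^2}.$$

For $d=1$ write $L=i\xi m$, where $m=c-\frac12-a+i\xi(G+S\xi^2)b$. Let $m_*$ denote $m$ at $R=R_c$, $c=1$. We define $\mathcal E(G)$ as the set of $S>0$ for which $m_*$ has a real zero $\xi\ne0$.

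This set is finite. Indeed, any such zero is a zero of $\operatorname{Re}[(\frac12-a)/b]$. That function is real analytic on $\mathbb R$ and independent of $S$. By Lemma 3.3 it is asymptotic to $|\xi|^3$ at infinity, so it has finitely many zeros. Each nonzero one determines at most one value of $S$.

**Lemma 3.4.** *In each regime,*
$$|K_1|\Lambda\lesssim|\ell|,\qquad\omega|K|\Lambda\lesssim\delta^{1-d}|\ell|,\tag{3.5}$$
$$\sup_{K\ne0}\ \omega\,|M-M_0|=o(1),\tag{3.6}$$
$$\operatorname{Re}\ell=\tfrac\delta3\big[\rho K_1^2+\beta(dK_1^2-|K|^2)-|K|^4\big]+O\big(\varepsilon|K|^2\langle K\rangle^4\big).\tag{3.7}$$
*In particular, $M$ is bounded on $\mathcal X$, and $\|\ell^{-1}\|_{\mathcal Y\to\mathcal X}\lesssim\delta^{1-d}$.*

*Proof.* Lemma 3.3(3) gives
$$\operatorname{Re}L=\tfrac2{15}R\xi^2-\tfrac13Gr^2-\tfrac13Sr^4+O(\varepsilon^2r^2+r^4+Sr^6).$$
This is (3.7) after rescaling.

Once (3.5) is known, $|M|+M_0\lesssim N^{-2}+\varepsilon^2$ for $|K|\ge N$. So it suffices to prove (3.6) for bounded $K$.

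*The case $d=2$.* Since $R\lesssim\delta\varepsilon$, Lemma 3.3(2) gives
$$|a-a_0|\lesssim R\mu\lesssim\delta(\varepsilon^2+\mu^2),\qquad|b-b_0|\lesssim Rb_0.$$
With $a_0,b_0$ in place of $a,b$, the first term of (3.4) is imaginary and the second is real. The errors can therefore be absorbed, and
$$
|\ell|\gtrsim|K_1|\big(1+(\mu/\varepsilon)^2\big)+\delta\big(\beta|K|^2+|K|^4\big)\langle\varepsilon K\rangle^{-3}.\tag{3.8}
$$
The last term dominates $\delta|K|(\mu/\varepsilon)^3$. This proves the first bound in (3.5), and the second when $|K|\ge1$. For $|K|\le1$, the second follows from (3.8) and
$$\delta^{-1/2}|K_1|^{3/4}|K|\le\delta^{-3/4}\big(|K_1|+\delta|K|^4\big).$$

For bounded $K$ we have $\ell=iK_1(1+|K|^2)+O(\delta)$. Since $M$ is bounded, $|M-M_0|\lesssim\min(1,\delta/|K_1|)$. Hence $\omega|M-M_0|\lesssim\delta^{1/4}$.

*The case $d=1$.* For $|\xi|\le1$, Lemma 3.3(4) gives
$$
m=\varepsilon^2+\xi^2+\Big(\frac{2R}5-G\Big)\Big(-\frac{i\xi}3+\frac{5R\xi^2}{56}\Big)+\frac{iS\xi^3}3+O\big(|\xi|(\varepsilon^2+\xi^2+S|\xi|^3)\big).
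$$
Since $2R/5-G=\rho\delta\varepsilon$, it follows that
$$
m=\big(\varepsilon^2+\xi^2+\tfrac i3S\xi^3\big)\big(1+O(|\xi|)+o(1)\big).
$$
This proves (3.6) for bounded $K$. It also proves (3.5) for $|\xi|\le\xi_0$, with $\xi_0>0$ small and fixed.

For $|\xi|\ge\xi_0$ we need $|m|\gtrsim1+S$. In (B), Lemma 3.3(1) gives $|m|\ge S|\xi|^3|b|-C\gtrsim S$, because $S$ is large. In (C), $m_*$ has no zero on this set and $\operatorname{Re}m_*\to\frac12$ at infinity, so $|m_*|\gtrsim1$. By Lemma 3.3(2), $m-m_*=o(1)$ uniformly in $\xi$. ∎

## 4. Exact reduction to a scalar equation

**Proposition 4.1.** *Fix $A>0$. Let $\|f\|_{\mathcal X}\le A$ and $\eta=\varepsilon^2f(\varepsilon\,\cdot)$. For small $\varepsilon$ there is a classical solution $(u,p)$ of (1.1), tending to the Nusselt flow as $|x|\to\infty$, for which (1.2) is equivalent to*
$$
\ell f=\partial_1(f^2)+\mathcal R(f).\tag{4.1}
$$
*On this ball the map $\mathcal R$ takes values in $\mathcal Y$, and its norm and Lipschitz constant are both $O_A(\varepsilon)$.*

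*Proof.* We allow complex $f$ with $\|f\|_{\mathcal X}<2A$, reading $|\nabla\eta|^2$ as $\nabla\eta\cdot\nabla\eta$. All constructions below are holomorphic in $f$. The Lipschitz bound will therefore follow from the norm bound by Cauchy's estimate.

**Step 1: change of unknowns.** Put $h=1+\eta$, $\zeta=z/h$ and $P=G\eta-S\kappa(\eta)$. Write
$$u=h^2U(\zeta)e+v,\qquad p=\tilde P+\pi,\qquad\tilde P=e^{(\zeta-1)|\nabla_x|}P.$$
The first term of $u$ is $(hz-z^2/2)e$, the Nusselt flow at the local thickness. In the variables $(x,\zeta)$, the physical gradient is
$$\nabla^\eta=(\nabla_x-\zeta h^{-1}\nabla\eta\,\partial_\zeta,\ h^{-1}\partial_\zeta).$$
Define $\Delta^\eta$, $\operatorname{div}^\eta$ and $\mathbb D^\eta$ accordingly. Then (1.1) becomes $v|_{\zeta=0}=0$ and
$$
\begin{aligned}
&-\Delta^\eta v+\nabla^\eta\pi+R\big((h^2U-c)e+v\big)\cdot\nabla^\eta v+Rh\big(U'w+\zeta v_\parallel\cdot\nabla\eta\big)e\\
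&\hspace{8em}=h\zeta\big[\Delta\eta-R(h^2U-c)\partial_1\eta\big]e-\nabla^\eta\tilde P,\\
&\operatorname{div}^\eta v=-h\zeta\,\partial_1\eta,\\
&(\pi I-\mathbb D^\eta v)n=-h|\nabla\eta|^2e-h\,\partial_1\eta\,(\nabla\eta,0)\qquad\text{at }\zeta=1.
\end{aligned}\tag{4.2}
$$

Let $P_0=(G-S\Delta)\eta$, with extension $\tilde P_0$ defined like $\tilde P$. Separating the terms that are linear in $(\eta,v,\pi)$, we write (4.2) as
$$\mathcal L(v,\pi)=\mathcal S+\mathcal N(\eta;v,\pi),$$
where
$$\mathcal S=\big(\zeta[\Delta\eta-R(U-c)\partial_1\eta]e-\nabla\tilde P_0,\ -\zeta\partial_1\eta,\ 0\big).$$

**Step 2: size of the data.** We have
$$\varepsilon^d|\hat\eta(k)|\lesssim\varepsilon^2\Lambda^{-1}\langle k\rangle^{-5/2}\Phi.$$
The weights satisfy
$$\mu\le\varepsilon\Lambda,\qquad|\xi|\lesssim\varepsilon\Lambda\langle k\rangle\omega,\qquad G\mu\lesssim\varepsilon\Lambda\omega,\qquad S\mu^3\le\varepsilon^2\Lambda\omega.$$
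These are immediate where $\omega=1$. Where $\omega<1$, they follow from $|K_1|\le\omega$ and
$$Gr+Sr^3=\varepsilon^2\delta(\beta|K|+|K|^3)\le\varepsilon^2\omega.$$
Consequently
$$
\|\eta\|_{B^{5/2}_\Phi}\lesssim\varepsilon^2,\qquad
\|\nabla\eta\|_{B^{3/2}_\Phi}+\|\partial_1\eta\|_{B^{3/2}_\Psi}+\|G\mu\eta\|_{B^{1/2}_\Psi}+\|S\mu^2\nabla\eta\|_{B^{3/2}_\Psi}\lesssim\varepsilon^3.\tag{4.3}
$$

Since $\mu(k)^2\le2\mu(k')^2+2\mu(k-k')^2$, Lemma 2.1(2) shows that
$$\|g\|_{B^{3/2}_\Phi}+\|S\mu^2g\|_{B^{3/2}_\Psi}$$
is an algebra norm up to a uniform constant. In this norm $\nabla\eta=O(\varepsilon^3)$, so
$$\nabla\eta\,(1+|\nabla\eta|^2)^{-1/2}-\nabla\eta=O(\varepsilon^9).$$
Moreover $\|re^{(\zeta-1)r}\|_{L^2(0,1)}\lesssim\mu\langle k\rangle^{1/2}$. Hence
$$
\|\nabla\tilde P_0\|_{Z^0_\Psi}\lesssim\varepsilon^3,\qquad\|\nabla(\tilde P-\tilde P_0)\|_{Z^0_\Psi}\lesssim\varepsilon^9,\tag{4.4}
$$
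where the gradient includes $\partial_\zeta$. In particular, $\|\mathcal S\|_{\mathcal F}\lesssim\varepsilon^3$.

**Step 3: the nonlinear terms.** Expand $h^{-1}-1$ as a power series in $B^{5/2}_\Phi$. Apart from $\nabla(\tilde P-\tilde P_0)$, each term of $\mathcal N$ is then a polynomial in $\zeta$ times a product of at least two small factors. At least one factor is a derivative of $\eta$, a component of $\nabla\tilde P$, or $v$, $\pi$ or one of their derivatives.

These products have the regularity required by (P1) and (P2):

* In the momentum equation, the coefficients involve at most two derivatives of $\eta$. They lie in $B^0_\Phi$ and multiply $Z^0$.
* In the other two equations, they involve at most one derivative of $\eta$. They lie in $B^{3/2}_\Phi$ and multiply $Z^1$ and $B^{1/2}$.
* The term $v\cdot\nabla^\eta v$ is covered by $Z^1\times Z^0\to Z^0$.

It remains to check that each term in the components $F_\perp$, $E$ and $T_\perp$ has a factor of weight $\Psi$:

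* In $F_\perp$, every term contains $v_\perp$, $\pi$ or $\nabla\tilde P$.
* In $E$, the source contains $\partial_1\eta$. The only nonlinear term involving $v_1$ is $\zeta h^{-1}\partial_1\eta\,\partial_\zeta v_1$. All other terms contain $v_\perp$.
* In $T_j$ with $j\ne1$, the source contains $\partial_1\eta$. In $\sum_in_i(\partial_i^\eta v_j+\partial_j^\eta v_i)$, the component $v_1$ occurs only multiplied by $n_1=-\partial_1\eta$. All other terms contain $v_\perp$ or $\pi$.

By (4.3) and (4.4), on a ball $\|(v,\pi)\|_{\mathcal U}\le C\varepsilon^3$ the map $\mathcal N$ has norm $O(\varepsilon^5)$ in $\mathcal F$ and Lipschitz constant $O(\varepsilon^2)$. Put $(v^0,\pi^0)=\mathcal L^{-1}\mathcal S$. Lemma 3.2 and the contraction principle give a unique solution in such a ball, with
$$
\|(v,\pi)\|_{\mathcal U}\lesssim\varepsilon^3,\qquad\|(v-v^0,\pi-\pi^0)\|_{\mathcal U}\lesssim\varepsilon^5.\tag{4.5}
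$$
It depends holomorphically on $\eta$ and continuously on $(R,c)$. By uniqueness, it is real for real $\eta$ and respects the reflection in $x_2$.

**Step 4: regularity and decay.** Let $f$ be real. By Lemma 2.1(3) and the Riemann–Lebesgue lemma, $v$ and $\pi$ are $C^7$ in $x$ with values in $H^2(0,1)$ and $H^1(0,1)$ respectively, and they vanish at infinity. The functions $\eta$ and $\tilde P$ are at least $C^7$ and also vanish at infinity.

Put $n_\zeta=(-\zeta\nabla\eta,1)$. Differentiating the divergence equation in $\zeta$ shows that $n_\zeta\cdot\partial_\zeta^2v$ is continuous. The momentum equation shows that
$$-h^{-2}|n_\zeta|^2\partial_\zeta^2v+h^{-1}n_\zeta\partial_\zeta\pi$$
is continuous. Its scalar product with $n_\zeta$ gives continuity of $\partial_\zeta\pi$, and continuity of $\partial_\zeta^2v$ follows. Thus $u\in C^2$ and $p\in C^1$ up to the boundary.

**Step 5: the kinematic condition.** Since $\operatorname{div}u=0$, condition (1.2) says that $c\,\partial_1\eta=\operatorname{div}\int_0^hu_\parallel\,dz$. That is,
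$$c\,\partial_1\eta=\partial_1(h^3/3)+J,$$
where
$$
J=\operatorname{div}\Big(h\int_0^1v_\parallel\,d\zeta\Big)=\big(-w+v_\parallel\cdot\nabla\eta\big)\big|_{\zeta=1}-\tfrac12h^2\partial_1\eta.
$$
The second expression comes from the divergence equation in (4.2). The linear part of $J$ is
$$J_0=\operatorname{div}\int_0^1v^0_\parallel\,d\zeta=-w^0|_{\zeta=1}-\tfrac12\partial_1\eta.$$

To compute it, put $\tilde v=v^0+\zeta\eta e$ and $p^0=\pi^0+\tilde P_0$. Then
$$-\Delta\tilde v+\nabla p^0+R(U-c)\partial_1\tilde v+RU'w^0e=0,\qquad\operatorname{div}\tilde v=0.$$
At $\zeta=1$ we have $\partial_\zeta\tilde v_\parallel+\nabla_xw^0=\eta e$ and $p^0-2\partial_\zeta w^0=P_0$.

Write $\varphi=\widehat{w^0}$, which lies in $V$. The divergence in $x$ of the tangential momentum equations gives
$$r^2\widehat{p^0}=\varphi'''-r^2\varphi'-t(U-c)\varphi'+tU'\varphi.$$
Substitute this into the normal momentum equation and the boundary conditions. We find that $\varphi$ solves (3.2), with boundary pair (3.3) equal to $(-i\xi\hat\eta,\ r^2\hat P_0)$. Therefore
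$$\varphi(1)=-i\xi a\hat\eta-r^2b\hat P_0.$$
Comparing with (3.4) gives $(c-1)\partial_1\eta-J_0=L\eta$. So (1.2) is exactly
$$
L\eta=\partial_1(\eta^2)+\mathcal R^\sharp,\qquad\mathcal R^\sharp=\tfrac13\partial_1(\eta^3)+J-J_0.\tag{4.6}
$$

For $r\le1$, use the first expressions for $J$ and $J_0$. They show that $\mathcal R^\sharp$ is the divergence of
$$\tfrac13\eta^3e+\int_0^1\big(v_\parallel-v^0_\parallel+\eta v_\parallel\big)\,d\zeta.$$
By (4.3) and (4.5), the first component is $O(\varepsilon^5)$ in $B^0_\Phi$. The second, if $d=2$, is $O(\varepsilon^5)$ in $B^0_\Psi$.

For $r\ge1$, use the second expressions. They give $\|\mathcal R^\sharp\|_{B^{3/2}_\Phi}\lesssim\varepsilon^5$, and $\Phi=\Psi$ in this range. In both ranges,
$$\varepsilon^d|\widehat{\mathcal R^\sharp}(k)|\lesssim\varepsilon^5\langle k\rangle^{-5/2}(|\xi|\Phi+r\Psi).$$
Define $\mathcal R(f)$ by $\mathcal R^\sharp(x)=\varepsilon^5\mathcal R(f)(\varepsilon x)$. Then (4.6) is (4.1), and $\|\mathcal R(f)\|_{\mathcal Y}\lesssim\varepsilon$. ∎

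## 5. Solving up to a multiplier

Let $(\cdot,\cdot)$ denote the integral pairing. We add an unknown $\lambda\in\mathbb R$ and consider
$$
\ell f=\partial_1(f^2+\lambda\,\partial_1Q)+\mathcal R(f),\qquad(f,\partial_1Q)=0.\tag{5.1}
$$

**Lemma 5.1.** *The map*
$$\mathcal A(g,\lambda)=\big(g-M_0(2Qg+\lambda\partial_1Q),\ (g,\partial_1Q)\big)$$
*is invertible on $\mathcal X\times\mathbb R$, with uniformly bounded inverse.*

*Proof.* Let $\|F\|_{\mathcal X}+|s|\le1$. With $g=F+g_1$, the equation $\mathcal A(g,\lambda)=(F,s)$ becomes
$$(1-\Delta-2Q)g_1=2QF+\lambda\partial_1Q,\qquad(g_1,\partial_1Q)=s-(F,\partial_1Q).$$
Any solution $g\in\mathcal X$ is bounded, so $g_1=M_0(2Qg+\lambda\partial_1Q)$ lies in $H^2$.

In our symmetry class, the kernel of $1-\Delta-2Q$ is spanned by $\partial_1Q$. Also $\|QF\|_{L^2}\lesssim1$. The Fredholm alternative gives a unique solution $(g_1,\lambda)$, with $\|g_1\|_{H^2}+|\lambda|\lesssim1$.

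By (2.1),
$$|\hat g_1|\lesssim\langle K\rangle^{-2}\big(|\hat Q|*|\hat g_1|+\Psi/\Theta\big).$$
The convolution is bounded by the Cauchy–Schwarz inequality. Convolution with $|\hat Q|$ preserves bounds by $\Psi/\Theta$ and by each power $\langle K\rangle^{-j}$. Induction therefore gives
$$|\hat g_1|\lesssim_j\langle K\rangle^{-2j}+\Psi/\Theta.$$
Taking $j=8$ yields $\|g_1\|_{\mathcal X}\lesssim1$. ∎

**Proposition 5.2.** *In each regime, (5.1) has a solution with $\|f-Q\|_{\mathcal X}+|\lambda|=o(1)$. For fixed $G$ and $S$, the number $\lambda$ depends continuously on $(\varepsilon,R)$.*

*Proof.* Equation (5.1) says that $\mathcal G(f,\lambda)=0$, where
$$\mathcal G(f,\lambda)=\big(f-M(f^2+\lambda\partial_1Q)-\ell^{-1}\mathcal R(f),\ (f,\partial_1Q)\big).$$
Since $Q=M_0Q^2$, we have $\mathcal G(Q+g,\lambda)=\mathcal A(g,\lambda)-(\mathcal H(g,\lambda),0)$, with
$$\mathcal H(g,\lambda)=(M-M_0)(Q^2+2Qg+\lambda\partial_1Q)+M(g^2)+\ell^{-1}\mathcal R(Q+g).$$

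Work on the ball $\|g\|_{\mathcal X}+|\lambda|\le\alpha$, where $\alpha\le1$. We estimate the three terms of $\mathcal H$.

* In the first, $M-M_0$ acts on a function whose Fourier transform is $O(\Psi/\Theta)=O(\omega\Phi/\Theta)$, by (2.1). By (3.6), this term has norm and Lipschitz constant $o(1)$.
* The second vanishes at $g=0$ and has Lipschitz constant $O(\alpha)$.
* By Lemma 3.4 and Proposition 4.1, the third has norm and Lipschitz constant $O(\varepsilon\delta^{1-d})$. This is $O(S^{-1})$ if $d=2$ and $O(\varepsilon)$ if $d=1$.

Fix $\alpha$ small. Then $\mathcal A^{-1}(\mathcal H,0)$ is a contraction of the ball, and its fixed point has norm $o(1)$. Moreover, on the ball,
$$
\|f-f'\|_{\mathcal X}+|\lambda-\lambda'|\lesssim\|\mathcal G(f,\lambda)-\mathcal G(f',\lambda')\|_{\mathcal X\times\mathbb R}.\tag{5.2}
$$

For continuity, fix $G$ and $S$ and return to unscaled variables. There the first equation of (5.1) reads
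$$
\eta=L^{-1}\Big[\partial_1\big(\eta^2+\lambda\varepsilon^4(\partial_1Q)(\varepsilon\,\cdot)\big)+\mathcal R^\sharp(\eta)\Big].
$$
Let $(\varepsilon',R')\to(\varepsilon,R)$. As functions of $k$, all our weights change by factors tending uniformly to $1$. So the unscaled spaces are fixed, and the rescalings of $Q$ and $\partial_1Q$ vary continuously in them.

The remainder $\mathcal R^\sharp(\eta)$ depends on $(\varepsilon,R)$ only through $(c,R)$, and does so continuously. Finally, $L'/L\to1$ uniformly in $k\neq0$, where $L'$ is the new symbol. Indeed, Lemma 3.3(2) gives
$$|L'-L|\le C_{G,S}\big(|c'-c|+|R'-R|\big)|\xi|,$$
while $|L|\gtrsim\varepsilon^2|\xi|$.

Thus the old solution $(\eta,\lambda)$, rescaled with $\varepsilon'$, lies in the ball for the new parameters, and its residual tends to zero. Now apply (5.2). ∎

## 6. Energy balance and proof of the theorems

**Lemma 6.1.** *The solution in Proposition 5.2 satisfies*
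$$
-\frac{3\lambda}{\delta}\,(1+o(1))=\rho-C_d+o(1)+O(S^{-1}).\tag{6.1}
$$

*Proof.* Take the Fourier transform of (5.1), multiply by $(2\pi)^{-d}\overline{\hat f}$, integrate, and take real parts. The integrals converge absolutely, because $|K_1|\Phi\le\langle K\rangle\Psi$ and $\Phi\in L^1$.

The cubic term is a multiple of
$$\iint K_1\,\hat f(K)\hat f(K')\hat f(-K-K')\,dK\,dK'.$$
This converges absolutely, since $K_1\hat f\in L^\infty$ and $\hat f\in L^1$. It vanishes after symmetrizing in the three frequencies.

The remainder contributes at most
$$C\varepsilon\int(|K_1|\Phi+|K|\Psi)\Phi\,dK\lesssim\varepsilon.$$
By Lemma 2.1(3), the error in (3.7) also contributes $O(\varepsilon)$. Hence, with $L^2$ norms,
$$
\frac\delta3\Big[\rho\|\partial_1f\|^2+\beta\big(d\|\partial_1f\|^2-\|\nabla f\|^2\big)-\|\Delta f\|^2\Big]=-\lambda(\partial_1Q,\partial_1f)+O(\varepsilon).
$$
By (2.1), $\|\nabla(f-Q)\|_{H^2}=o(1)$. The term containing $\beta$ vanishes identically if $d=1$. If $d=2$ it is $o(1)$, because $\beta$ is bounded and $Q$ is radial. Divide by $\delta\|\partial_1Q\|^2/3$ and use $\varepsilon/\delta=S^{-1}$. ∎

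If $\lambda=0$, then $f$ solves (4.1). Proposition 4.1 then gives a solitary wave, and (2.1) gives (1.3). It therefore suffices to find a zero of $\lambda$.

**Proof of Theorem 1.** Fix $R,G,S$ as in the statement. Let $\varepsilon$ range over the compact interval on which
$$\rho=\frac{2(R-5G)}{5S\varepsilon^2}\in[C_2/2,\,2C_2].$$
On this interval,
$$\beta=\frac{5G\rho}{2(R-5G)}\le\frac{C_2\tau}{1-\tau},\qquad\delta^2=\frac{2(R-5G)S}{5\rho}\lesssim RS.$$
So we are in regime (A) once $\delta_*$ is small.

By (6.1), $\lambda$ has opposite signs at the two endpoints. It is continuous, so it vanishes in between. At any zero, (6.1) gives $\rho=C_2+o(1)$, which is the stated formula for $\varepsilon^2$. ∎

**Proof of Theorem 2(a).** Repeat the argument in regime (B), with
$$\rho=\frac{2(R-R_c)}{5S\varepsilon^2}\in[C_1/2,\,2C_1].$$
Here $\delta^2\lesssim(R-R_c)S$, and $2/(5C_1)=14/25$. ∎

**Proof of Theorem 2(b).** Fix $G>0$ and $S\notin\mathcal E(G)$. In regime (C), the term $O(S^{-1})$ in (6.1) is bounded by a constant $C_*$ that does not depend on $\rho_1$. Choose $\rho_1=C_1+C_*+1$.

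For each small $\varepsilon$, let
$$R=R_c+\tfrac52\rho S\varepsilon^2,\qquad|\rho|\le\rho_1.$$
These values of $R$ are positive. By (6.1), $\lambda$ has opposite signs at $\rho=\pm\rho_1$, so it vanishes at an intermediate value. ∎

## 7. The wake

On the scale of its core, the localized wave is asymptotically radial. On the longer scale $x_1\sim(\delta\varepsilon)^{-1}$ it is not.

**Proposition 7.1.** *Let $G=0$ in Theorem 1. As $RS+S^{-1}\to0$, the functions $\delta^{-1}f(x_1/\delta,x_2)$ converge in $\mathcal S'(\mathbb R^2)$. The Fourier transform of the limit in $x_2$ is*
$$
\hat Q(0,K_2)\Big[\boldsymbol\delta_0(x_1)-\gamma e^{\gamma x_1}\mathbf 1_{\{x_1<0\}}\Big],\qquad\gamma=\frac{K_2^4}{3(1+K_2^2)},
$$
*where $\boldsymbol\delta_0$ is the Dirac mass.*

The first term is the core. The second is a wake lying entirely behind it. At every nonzero transverse frequency, the mass of the wake exactly cancels that of the core.

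*Proof.* The Fourier transform of the rescaled function is $\hat f(\delta s,K_2)$. With $f=Q+g$,
$$\hat f=M\,\widehat{Q^2}+M\,\widehat{(2Qg+g^2)}+\ell^{-1}\widehat{\mathcal R(f)}.$$
Evaluate this at $K_1=\delta s$.

Lemma 2.1(1) gives $\Phi*\Phi\lesssim1+\delta|K_1|^{-1/2}$. Together with (2.1), this bounds the second term by $o(1)(1+|s|^{-1/2})$.

By (3.8), $|K|/|\ell|\lesssim\delta^{-1}(1+|s|^{-3/4})$. Also $|K_1|\Phi/|\ell|\lesssim1+\delta^{-1/4}|s|^{-3/4}$. So the third term is $O(S^{-1})(1+|s|^{-3/4})$.

The first term is bounded. By (3.4) and Lemma 3.3,
$$\delta^{-1}\ell(\delta s,K_2)\to is(1+K_2^2)-K_2^4/3.$$
Since $\widehat{Q^2}=(1+|K|^2)\hat Q$, the first term converges almost everywhere to
$$\hat Q(0,K_2)\,\frac{is}{is-\gamma}=\hat Q(0,K_2)\Big(1-\frac{\gamma}{\gamma-is}\Big).$$
Dominated convergence against Schwartz functions completes the proof. ∎
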